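\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{booktabs}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\indc}[1]{\mathbf{1}\{{#1}\}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\dist}{\mathrm{dist}}

\title{Online Metric Matching with Arriving Servers:\\
Tight Randomized Bounds for $k$-Taxi on Ultrametrics}
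\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online metric matching with arriving servers, both servers and requests appear over time in a metric space. Each request must be matched at once to an available server, at a cost equal to their distance. Let $k$ bound the number of servers that are available simultaneously. This model contains the hard $k$-taxi problem, for which deterministic algorithms have competitive ratio at least $2^k-1$, even on ultrametrics.

Our main result is that the randomized competitive ratio on ultrametrics is $\Theta(k)$, both for the general model and for $k$-taxi. The upper bound does not depend on the number of points, the height of the underlying tree, or the length of the input. To our knowledge, the best previous bounds in terms of $k$ alone were $\Omega(\log k)$ and $O(2^k)$. As a consequence, the $O(2^k\log n)$ bound for $k$-taxi on $n$-point metrics improves to $O(k\log n)$. We also show an $\Omega(k^2)$ lower bound for general metrics. Our algorithm tracks pessimistic estimates of the flow of an optimal matching across the edges of the tree, using a rule that is invariant under the arrival of servers.
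\end{abstract}

\section{Introduction}

Online metric matching asks for an irrevocable assignment of arriving requests to servers in a metric space, with the goal of minimizing the total distance between matched pairs. In its classic form, every server is present from the start. In ride-hailing, the standard motivation for the problem, supply is instead replenished all the time: drivers join the platform, and a driver who finishes a ride becomes available again somewhere else.

We study the version in which servers also arrive online. The natural parameter is then the largest number $k$ of servers available at any one time, since the total number of servers grows with the length of the input. The best-known special case is the \emph{(hard) $k$-taxi problem}, introduced in~\cite{FRR90}. There, a trip consists of a pickup point and a drop-off point, and the algorithm pays only for driving an empty taxi to the pickup point. A trip is thus a request followed by the arrival of a server. When the two points of every trip coincide, we recover the $k$-server problem.

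Most randomized algorithms for these problems first embed the metric space into an ultrametric, or equivalently a Hierarchically well-Separated Tree (HST). Their competitive ratio is the product of the distortion of the embedding and the ratio on the tree. Li, Vitercik, and Yang~\cite{LVY25} avoid the first factor for smoothed instances of online metric matching, and they name $k$-taxi as a target for further work.

For $k$-taxi, however, the main loss is in the second factor. Coester and Koutsoupias~\cite{CK19} give a $(2^k-1)$-competitive algorithm on HSTs and prove that this is optimal against adaptive adversaries. Against the usual oblivious adversary, later algorithms avoid the exponential dependence on $k$ only by depending on the number of points or on the aspect ratio~\cite{BBCS21,BCN23,GKP24}. Meanwhile, the known lower bounds are the polylogarithmic ones inherited from $k$-server (see~\cite{CP26}). Thus, even on HSTs, the ratio as a function of $k$ could have been logarithmic, exponential, or anything in between. In this paper, we determine it up to a constant factor.

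\subsection{Our Results}

\paragraph{Main result.}
We show that the randomized competitive ratio on ultrametrics is $\Theta(k)$ (Theorem~\ref{thm:main}). The upper bound holds for arbitrary interleavings of servers and requests, on every ultrametric, and with no additive constant. The lower bound already holds for $k$-taxi on a finite ultrametric. To the best of our knowledge, this is the first upper bound for $k$-taxi on ultrametrics that is subexponential in $k$ and independent of the space. Together with~\cite{CK19}, it gives an exponential separation between oblivious and adaptive adversaries.

\paragraph{General metrics.}
By the embedding of~\cite{FRT04}, we obtain an $O(k\log n)$-competitive algorithm on every $n$-point metric, with no dependence on the aspect ratio. We also prove that there are metrics on which every randomized $k$-taxi algorithm has ratio $\Omega(k^2)$ (Theorem~\ref{thm:general}). Hence general metrics are harder than ultrametrics by a factor of $\Omega(k)$, whether or not an algorithm uses embeddings. Table~\ref{tab:comparison} compares these bounds with prior work.

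\begin{table}[t]
\centering
\small
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Metric Space} & \textbf{Bound} & \textbf{Competitive Ratio} & \textbf{Reference}\\
\midrule
Ultrametric & Upper & $2^k-1$ & \cite{CK19}\\
Ultrametric & Lower & $\Omega(\log k)$ & \cite{FKL91}\\
$n$ points & Upper & $O(2^k\log n)$ & \cite{CK19}\\
$n$ points & Upper & $2^{O(\sqrt{\log k\log\Delta})}\log_\Delta n$ & \cite{BCN23}\\
$n$ points & Upper & $O(\log^3\Delta\cdot\log^2(nk\Delta))$ & \cite{GKP24}\\
General & Upper & A function of $k$ alone & \cite{CHP26}\\
General & Lower & $\Omega(\log^2 k)$ & \cite{BCR23}\\
\midrule
Ultrametric & Upper and lower & $\Theta(k)$ & \textbf{Our work}\\
$n$ points & Upper & $O(k\log n)$ & \textbf{Our work}\\
General & Lower & $\Omega(k^2)$ & \textbf{Our work}\\
\bottomrule
\end{tabular}
\caption{Randomized bounds for $k$-taxi against oblivious adversaries, where $\Delta$ is the aspect ratio. The bounds that depend on $\Delta$ are incomparable with ours.}
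\label{tab:comparison}
\end{table}

\paragraph{Discussion.}
Our results have two limitations. First, we do not remove the factor $\log n$ for general metrics, so it remains open whether a ratio polynomial in $k$ is achievable on every metric space. Second, our algorithm is obtained through the minimax theorem, and we make no claim about its running time.

\subsection{Technical Overview}

Our upper bound uses the framework of the recent $O(\log^2 k)$-competitive $k$-server algorithm of~\cite{Ope26}. By the minimax theorem, we may assume that the input is drawn from a known distribution. We can then compute the posterior law of the number of servers that an optimal solution keeps in each subtree. A convex transformation of this law gives a pessimistic estimate of the count, which is superadditive over disjoint subtrees. The algorithm keeps at least this much fractional server mass in each subtree and parks any remaining mass at internal nodes. We take from~\cite{Ope26} the use of such estimates, affine in a slack parameter, and the way to track them lazily. We give all proofs in full.

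The posterior may fluctuate far more than the optimal solution moves, so the algorithm cannot afford to follow the estimates exactly. It needs slack that grows from the root toward the leaves. In~\cite{Ope26}, the slack of a subtree is determined by a measure of how many servers it contains. This breaks down when servers arrive: the adversary can then change the number of servers in any subtree at no cost, and the algorithm would have to move in response. Nor can the algorithm ignore events of tiny probability. A request must be served with probability one, and the cost of the optimal solution may be concentrated on such events.

We overcome these difficulties as follows. We work with the net flow of the optimal matching across each edge, which arrivals do not affect. At each node, we first assign every child a target that depends only on its own flow. If the node cannot meet these targets, it divides the shortfall among its children in proportion to how uncertain their flows are. Only the proportions are tracked, to additive precision $\theta=\Theta(1/k)$. We charge their updates to a potential that is homogeneous in the uncertainties, so the charge does not degrade when all of them are tiny. The tracking costs a factor $O(1/\theta)$.

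The slack parameter now appears only in the analysis, so changing it causes no movement. A node with $d$ uncertain children consumes $O(d\theta)$ slack if $d\ge 2$, and none if $d\le1$. An uncertain subtree holds more than half a server in expectation. Therefore at most $2k$ of them branch off any root-leaf path, and the total slack is $O(k\theta)=O(1)$, regardless of the height of the tree.

For the lower bounds, we reduce the problem of chasing small sets to $k$-taxi. Coester and Koutsoupias~\cite{CK19} give a reduction of this kind for deterministic algorithms. Our version issues trips that do not depend on the behavior of the algorithm, so it also applies to randomized algorithms. The $\Omega(k^2)$ bound then follows from~\cite{BCR23}. For ultrametrics, we give a recursive construction in which each level increases the size of the sets by one and the ratio by a constant.

\subsection{Related Work}

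\paragraph{Further related work on $k$-taxi.}
For general metrics, a ratio depending only on $k$ was long known only for $k=2$~\cite{FRR90,CK19}. It was obtained for $k=3$ in~\cite{CP26} and very recently for all $k$ in~\cite{CHP26}. Coester and Huang~\cite{CH26} achieve the ratio $O(2^k\log^2 m)$, where $m$ is the number of distinct points in the input. The smoothed version of the problem is studied in~\cite{CU25}.

\paragraph{Online metric matching.}
When all $n$ servers are present from the start, there is an $\Omega(\log n)$ lower bound~\cite{MNP06} and an $O(\log^2 n)$-competitive algorithm~\cite{BBGN14}. For i.i.d.\ requests, the bound of~\cite{GGPW19} was recently improved to a constant~\cite{FK26,FMV26}. Independent smooth requests in Euclidean space are treated in~\cite{LVY25}.

\paragraph{Randomized $k$-server and chasing small sets.}
Fractional algorithms on HSTs and their online rounding were developed in~\cite{BBMN15,BCL18}, and our rounding step follows the rebalancing method of~\cite{BBMN15}. For chasing sets of size $b$ in general metrics, a linear randomized lower bound appears in~\cite{FFK98}, and the optimal ratio is $\Theta(b^2)$~\cite{BCR22,BCR23}. Our ultrametric construction uses the idea of randomly alternating between two distant subspaces~\cite{KRR94,BKRS00}, together with the device from~\cite{BCR23} of letting the algorithm quit for a price.

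\section{Preliminaries}

Let $(\calX,\delta)$ be a metric space. An \emph{instance} $I$ is a finite sequence of \emph{events}, each of which is a server or a request located at a point of $\calX$. A request must be matched on arrival to an unmatched earlier server, at a cost equal to their distance. The instance is \emph{$k$-bounded} if, in every prefix, the number of servers minus the number of requests lies between $0$ and $k$.

We write $\cost(\calA;I)$ for the expected cost of an algorithm $\calA$, and $\opt(I)$ for the minimum cost of matching every request to a distinct earlier server. The algorithm is \emph{$\alpha$-competitive} if $\cost(\calA;I)\le\alpha\cdot\opt(I)$ for every $k$-bounded $I$.

A \emph{$k$-taxi instance} consists of $k$ servers followed by \emph{trips} $(u,v)$, each of which is a request at $u$ followed by a server at $v$. Such an instance is $k$-bounded. A $k$-taxi algorithm may see $v$ before serving $u$. Our upper bounds do not use this information. Our lower bounds allow it, and they also allow an additive constant in the definition of competitiveness.

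For a sequence $y(0),y(1),\ldots$, we write $\Delta y(t):=y(t)-y(t-1)$. From here on, $\Delta$ has only this meaning.

\subsection{Two Standard Reductions}

For multisets $A,B$ of equal size, let $\delta(A,B)$ be the minimum cost of a perfect matching between them. This distance satisfies the triangle inequality, and $\delta(A+x,B+x)=\delta(A,B)$ for every point $x$. The first reduction lets an algorithm move its servers freely between events.

\begin{lemma}\label{lem:lazy}
Suppose that an online procedure maintains multisets $V_0=\emptyset,V_1,V_2,\ldots$ in a metric space containing $\calX$, where $|V_t|$ is the number of servers available after event $t$. Charge it $\delta(V_{t-1}+s,V_t)$ if event $t$ is a server at $s$, and $\delta(V_{t-1},V_t+r)$ if it is a request at $r$. Then there is an online matching algorithm whose cost is at most the total charge. Moreover, this algorithm uses a server located at the request whenever it has one.
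\end{lemma}

\begin{proof}
Let $P_t$ be the multiset of available servers of the algorithm. Given a request at $r$, take a min-cost matching between $P_{t-1}$ and $V_t+r$, and use the server paired with the added copy of $r$. If $r\in P_{t-1}$, we can choose the matching so that this server is at $r$. For either type of event, the triangle inequality shows that the cost of the algorithm plus $\delta(P_t,V_t)$ is at most $\delta(P_{t-1},V_{t-1})$ plus the charge. Summing over $t$ proves the lemma.
\end{proof}

The second reduction lets us assume a known input distribution. Its proof is deferred to Appendix~\ref{app:minimax}.

\begin{lemma}\label{lem:minimax}
Suppose that for every finitely supported distribution $\D$ over $k$-bounded instances in $\calX$, some online algorithm $\calA_\D$ satisfies $\E_{I\sim\D}[\cost(\calA_\D;I)]\le\alpha\cdot\E_{I\sim\D}[\opt(I)]$. Then there is an $\alpha$-competitive randomized algorithm on $\calX$.
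\end{lemma}

\subsection{Hierarchically Well-Separated Trees and Flows}

A metric is an \emph{ultrametric} if $\delta(x,z)\le\max\{\delta(x,y),\delta(y,z)\}$ for all $x,y,z$.

\begin{definition}[HSTs]
A \emph{$16$-HST} is a finite rooted tree whose leaves all have the same depth, in which the edge from a node $v$ of depth $j\ge1$ to its parent has length $w_v=w\cdot16^{-j}$ for some fixed $w>0$. Servers and requests are located at the leaves.
\end{definition}

Every finite ultrametric agrees, up to an absolute constant factor, with the leaf metric of a $16$-HST. Indeed, for each integer $j$ the relation $\delta(x,y)\le16^j$ is an equivalence relation, and its classes form one level of the tree. We use $\ch(v)$ for the set of children of $v$. Sums over $v$ that involve $w_v$ range over the non-root nodes.

Let $o_v(t)$ be the number of servers minus the number of requests among the first $t$ events that lie in the subtree of $v$.

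\begin{definition}[Feasible flows]
A real vector $q$ indexed by the nodes is a \emph{feasible flow at time $t$} if
\[
q_\rt=0,\qquad
\sum_{c\in\ch(v)}q_c\le q_v\ \text{ for every internal }v,\qquad
q_v+o_v(t)\ge0\ \text{ for every }v.
\]
\end{definition}

An integral feasible flow describes a multiset of nodes with exactly $q_v+o_v(t)$ elements in the subtree of each $v$. Of these, $q_v-\sum_{c\in\ch(v)}q_c$ are parked at $v$ itself when $v$ is internal. In a tree, the distance between two multisets is the sum over edges of the length times the difference between their counts below the edge. So for integral feasible flows $q(t)$ with $q(0)=0$, the charge in Lemma~\ref{lem:lazy} at time $t$ equals $\sum_v w_v|\Delta q_v(t)|$.

\subsection{Pessimistic Estimates}

For $p\in[0,1]$, put $u:=\min\{2p,1\}$ and define
\[
\chi(p):=(1-u)^2(1+2u),\qquad g(p):=u(1-u)^2.
\]
Both functions are continuously differentiable and vanish on $[1/2,1]$, and $g(p)>0$ exactly when $0<p<1/2$. Direct differentiation gives
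\begin{equation}\label{eqn:derivatives}
|\chi'|=12u(1-u)\le12\sqrt g,\qquad |g'|\le2,
\end{equation}
and shows that $\chi'$ is $24$-Lipschitz and $g'$ is $16$-Lipschitz.

For a bounded integer-valued random variable $X$, define its \emph{level} and its \emph{uncertainty} by
\[
m(X):=\sum_{a\in\Z}\Bigl(\chi(\Pr[X<a])-\indc{a\le0}\Bigr),\qquad
G(X):=\sum_{a\in\Z}g(\Pr[X<a]).
\]
Only finitely many terms are nonzero. The level is a smoothed lower quantile of $X$. Adding an integer constant to $X$ shifts $m(X)$ by that constant and leaves $G(X)$ unchanged. Our pessimistic estimate of $X$ with slack $\beta$ is
\[
R_\beta(X):=m(X)-\beta\, G(X).
\]

\begin{lemma}\label{lem:estimates}
Let $\beta\in[2,3]$, and let $X,X_1,\ldots,X_j$ be bounded integer-valued random variables on a common probability space.
\begin{enumerate}
\item If $X\ge b$ almost surely for an integer $b$, then $R_\beta(X)\ge b$.
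\item $R_\beta(X_1+\cdots+X_j)\ge R_\beta(X_1)+\cdots+R_\beta(X_j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $R_\beta(X)=\sum_a(\ell(\Pr[X<a])-\indc{a\le0})$, where
\[
\ell:=\chi-\beta g=(3-\beta)(1-u)^2+(\beta-2)(1-u)^3.
\]
The first claim follows since $\ell\ge0$ and $\ell(0)=1$.

For the second claim, note that $\ell$ is convex and $\ell(1/2)=\ell'(1/2)=0$. Hence
\[
\ell(p)=\int_0^{1/2}(1-p/y)^+\,y\,\ell''(y)\,\mathrm dy,
\]
and the nonnegative weights $y\,\ell''(y)$ integrate to $\ell(0)=1$. So it suffices to prove superadditivity with $\ell(p)$ replaced by $(1-p/y)^+$. The probabilities $\Pr[X<a]$ are nondecreasing in $a$, and $\sum_{a\le b}\Pr[X<a]=\E[(b-X)^+]$. Therefore
\[
\sum_{a\in\Z}\Bigl(\bigl(1-\Pr[X<a]/y\bigr)^+-\indc{a\le0}\Bigr)
=\max_{b\in\Z}\Bigl\{b-\frac1y\,\E[(b-X)^+]\Bigr\}.
\]
The right-hand side, which is the familiar formula for conditional value at risk, is superadditive because $(\sum_i b_i-\sum_iX_i)^+\le\sum_i(b_i-X_i)^+$.
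\end{proof}

\section{Fractional Algorithm}\label{sec:fractional}

In this section, we give a fractional algorithm for a known input distribution.

\begin{theorem}\label{thm:fractional}
Let $\D$ be a finitely supported distribution over $k$-bounded instances on a $16$-HST. There is a deterministic online procedure that knows $\D$ and maintains feasible flows $q(t)$, with $q(0)=0$, such that
\[
\E\Bigl[\sum_t\sum_vw_v|\Delta q_v(t)|\Bigr]\le O(k)\cdot\E[\opt(I)].
\]
\end{theorem}

We pad the instances to a common length with empty events, and let $\calF_t$ be the $\sigma$-field generated by the first $t$ events. A process is \emph{adapted} if its value at time $t$ is determined by these events.

Fix an optimal matching for each instance. Let $N_v(t)$ be the number of servers in the subtree of $v$ that have arrived by time $t$ and are not used by this matching for the first $t$ events. Define
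\[
X_v(t):=N_v(t)-o_v(t),\qquad D_v:=\E\Bigl[\sum_t|\Delta X_v(t)|\Bigr].
\]
Thus $X_v(t)$ is the net flow of the optimal matching into the subtree of $v$ up to time $t$. It depends on the future, so it is not adapted. We have $X_v(0)=0$, $X_\rt(t)=0$, and $X_v(t)=\sum_{c\in\ch(v)}X_c(t)$ for internal $v$. The arrival of a server leaves $X$ unchanged, and a request changes $X$ by $\pm1$ exactly on the path to its optimal partner. Hence
\begin{equation}\label{eqn:opt}
\sum_vw_vD_v=\E[\opt(I)].
\end{equation}

Let $m_v(t)$ and $G_v(t)$ be the level and the uncertainty of $X_v(t)$ under its conditional law given $\calF_t$. Both are adapted. We call $v$ \emph{uncertain} at time $t$ if $G_v(t)>0$. For an internal node $v$, let $d_v(t)$ be its number of uncertain children, and let
\[
\Gamma_v(t):=\sum_{c\in\ch(v)}G_c(t).
\]
The following fact is the only place where the analysis uses that the instance is $k$-bounded.

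\begin{fact}\label{fact:few}
At any time, a family of uncertain nodes with pairwise disjoint subtrees has at most $2k$ members.
\end{fact}

\begin{proof}
If $v$ is uncertain, then $0<\Pr[N_v(t)<a\mid\calF_t]<1/2$ for some integer $a$, since $N_v(t)$ and $X_v(t)$ differ by an $\calF_t$-measurable integer. As $N_v(t)\ge0$, we must have $a\ge1$, and so $\E[N_v(t)\mid\calF_t]>1/2$. The counts $N_v(t)$ of disjoint subtrees sum to at most $k$.
\end{proof}

Set $\theta:=1/(100k)$. The algorithm relies on two trackers. The first follows the level of each node.

\begin{lemma}\label{lem:level}
For every non-root node $v$, there is an adapted process $\hat m_v(t)$ with $\hat m_v(0)=0$ such that
\[
|\hat m_v(t)-m_v(t)|\le\theta\,G_v(t)\quad\text{for all }t,
\qquad\text{and}\qquad
\E\Bigl[\sum_t|\Delta\hat m_v(t)|\Bigr]\le\frac{168}{\theta}D_v.
\]
\end{lemma}

The second follows the relative uncertainties of the children of each node.

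\begin{lemma}\label{lem:shares}
For every internal node $v$, there is an adapted probability vector $\pi^v(t)$ on $\ch(v)$ such that, whenever $\Gamma_v(t)>0$,
\[
\pi^v_c(t)\le\frac{1}{1-2\theta d_v(t)}\cdot\frac{G_c(t)}{\Gamma_v(t)}\qquad\text{for all }c\in\ch(v).
\]
Moreover,
\[
\E\Bigl[\sum_t\Gamma_v(t)\norm{\Delta\pi^v(t)}_1\Bigr]\le\frac{360}{\theta}\sum_{c\in\ch(v)}D_c.
\]
\end{lemma}

We now describe the algorithm. At each time, it computes $q$ from the root downward, starting with $q_\rt:=0$. Given $q_v$ for an internal node $v$, it sets
\begin{equation}\label{eqn:rule}
s_v:=\Bigl(\sum_{c\in\ch(v)}\hat m_c-q_v\Bigr)^+,
\qquad
q_c:=\hat m_c-s_v\,\pi^v_c\quad\text{for }c\in\ch(v).
\end{equation}
In words, every child receives its tracked level, less its share of the \emph{shortfall} $s_v$. The next lemma shows that the tracking errors do not accumulate with depth.

\begin{lemma}\label{lem:invariant}
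At every time, we have $q_v\ge m_v-3G_v$ for every node $v$, and $s_v\le4\Gamma_v$ for every internal node $v$.
\end{lemma}

We prove these three lemmas in Sections~\ref{sec:proof-invariant}--\ref{sec:proof-shares}, and first use them to prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:fractional}]
By~\eqref{eqn:rule}, we have $q(0)=0$ and $\sum_{c\in\ch(v)}q_c=\min\{\sum_{c\in\ch(v)}\hat m_c,\,q_v\}\le q_v$. Since $X_v(t)\ge-o_v(t)$ always holds, Lemmas~\ref{lem:invariant} and~\ref{lem:estimates} give $q_v(t)\ge-o_v(t)$. So $q(t)$ is feasible.

To bound the movement, write
\[
\Delta\bigl(s_v\pi^v\bigr)(t)=s_v(t)\,\Delta\pi^v(t)+\Delta s_v(t)\,\pi^v(t-1),
\]
and note that $|\Delta s_v(t)|\le|\Delta q_v(t)|+\sum_{c\in\ch(v)}|\Delta\hat m_c(t)|$. Together with $s_v\le4\Gamma_v$, this yields
\[
\sum_{c\in\ch(v)}|\Delta q_c(t)|
\le|\Delta q_v(t)|+2\sum_{c\in\ch(v)}|\Delta\hat m_c(t)|+4\,\Gamma_v(t)\norm{\Delta\pi^v(t)}_1.
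\]
Let $M_v:=\E[\sum_t|\Delta q_v(t)|]$. By Lemmas~\ref{lem:level} and~\ref{lem:shares},
\[
\sum_{c\in\ch(v)}M_c\le M_v+\frac{1776}{\theta}\sum_{c\in\ch(v)}D_c.
\]
Multiply this by the common length of the edges below $v$, and sum over all internal $v$. Since $M_\rt=0$, we obtain
\[
\sum_vw_vM_v\le\frac1{16}\sum_vw_vM_v+\frac{1776}{\theta}\sum_vw_vD_v.
\]
The theorem follows from~\eqref{eqn:opt} and $1/\theta=100k$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:invariant}}\label{sec:proof-invariant}

Fix a time and omit it from the notation. For each node $v$, define
\[
\beta_v:=2+34\,\theta\sum_{x}(d_x-1)^+,
\]
where $x$ ranges over the strict ancestors of $v$. Each such $x$ has at least $(d_x-1)^+$ uncertain children off the path from the root to $v$. All of these children have pairwise disjoint subtrees. By Fact~\ref{fact:few}, the sum is at most $2k$, and hence $\beta_v\in[2,3]$.

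We prove by induction from the root the stronger statement
\begin{equation}\label{eqn:invariant}
q_v\ge m_v-\beta_vG_v.
\end{equation}
At the root, both sides are zero. Suppose that~\eqref{eqn:invariant} holds for an internal node $v$. Applying Lemma~\ref{lem:estimates} to the conditional law given $\calF_t$, we get
\begin{equation}\label{eqn:parent}
q_v\ge\sum_{c\in\ch(v)}(m_c-\beta_vG_c).
\end{equation}
Since $\hat m_c\le m_c+\theta G_c$, it follows that
\begin{equation}\label{eqn:shortfall}
s_v\le(\beta_v+\theta)\,\Gamma_v\le4\Gamma_v,
\end{equation}
which is the second claim of the lemma.

If a child $c$ is not uncertain, then $\hat m_c=m_c$, and $s_v\pi^v_c=0$ because either $\Gamma_v=0$ or $\pi_c^v=0$. So $q_c=m_c$, and~\eqref{eqn:invariant} holds for $c$. Now let $c$ be an uncertain child. There are two cases.

Suppose first that $d_v=1$, so that $\beta_c=\beta_v$. Then $\pi^v_c=1$, and
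\[
q_c=\min\Bigl\{\hat m_c,\ q_v-\sum_{c'\in\ch(v)\setminus\{c\}}m_{c'}\Bigr\}.
\]
The first term is at least $m_c-\theta G_c$. The second is at least $m_c-\beta_vG_c$ by~\eqref{eqn:parent}. This proves~\eqref{eqn:invariant} for $c$, with no loss of slack.

Suppose next that $d_v\ge2$. By Fact~\ref{fact:few}, we have $2\theta d_v\le1/2$, so $(1-2\theta d_v)^{-1}\le1+4\theta d_v$. By~\eqref{eqn:shortfall} and Lemma~\ref{lem:shares},
\[
q_c\ge m_c-\bigl(\theta+(\beta_v+\theta)(1+4\theta d_v)\bigr)G_c.
\]
The coefficient of $G_c$ is at most
\[
\beta_v+2\theta+16\,\theta d_v\le\beta_v+17\,\theta d_v\le\beta_v+34\,\theta(d_v-1)=\beta_c.
\]
This completes the induction. \qed

\subsection{Proof of Lemma~\ref{lem:level}}\label{sec:proof-level}

Fix $v$. For $a\in\Z$, let
\[
p_a(t):=\Pr[X_v(t)<a\mid\calF_t],\qquad
\eta_a(t):=\bigl|\E[\Delta p_a(t)\mid\calF_{t-1}]\bigr|.
\]
By the tower property, $\eta_a(t)\le\E\bigl[\,|\indc{X_v(t)<a}-\indc{X_v(t-1)<a}|\,\big|\,\calF_{t-1}\bigr]$. Summing over $a$ and $t$ gives
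\begin{equation}\label{eqn:drift}
\E\Bigl[\sum_t\sum_a\eta_a(t)\Bigr]\le D_v.
\end{equation}
So each $p_a$ is a martingale up to a drift that the optimal matching pays for. The following lemma turns this into a bound on squared increments.

\begin{lemma}\label{lem:squares}
For each $a$, let $\hat p_a$ be an adapted process with $\hat p_a(0)=p_a(0)$ and $\hat p_a(t)\in\{\hat p_a(t-1),\,p_a(t)\}$ for all $t\ge1$. Then
\[
\E\Bigl[\sum_t\sum_a(\Delta\hat p_a(t))^2\Bigr]\le D_v.
\]
\end{lemma}

\begin{proof}
Consider the potential
\[
\Phi(\hat p,p):=(\hat p-p)^2+p(1-p)=\hat p^2+(1-2\hat p)\,p,
\]
which is nonnegative on $[0,1]^2$. Since $p_a(0)\in\{0,1\}$, we have $\Phi(\hat p_a(0),p_a(0))=0$.

In step $t$, we first update the second argument. The potential is affine in this argument, with a slope that is $\calF_{t-1}$-measurable and at most $1$ in absolute value. So its conditional expected increase is at most $\eta_a(t)$. We then update the first argument, which decreases the potential by exactly $(\Delta\hat p_a(t))^2$. Summing over $t$ and $a$ and applying~\eqref{eqn:drift} proves the claim.
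\end{proof}

We define the tracker as follows. Start from $\hat p_a(0):=p_a(0)$. At time $t$, compute the error
\[
e:=|\chi(\hat p_a(t-1))-\chi(p_a(t))|.
\]
If $e>\theta\,g(p_a(t))$, set $\hat p_a(t):=p_a(t)$. Otherwise, leave $\hat p_a$ unchanged. Let
\[
\hat m_v(t):=\sum_a\bigl(\chi(\hat p_a(t))-\indc{a\le0}\bigr).
\]
Then $\hat m_v(0)=0$ and $|\hat m_v(t)-m_v(t)|\le\theta G_v(t)$ by construction.

Consider an update of $\hat p_a$, and let $h:=|\Delta\hat p_a(t)|$. It changes $\hat m_v$ by $e$ in absolute value. By Taylor's theorem at $p_a(t)$ and~\eqref{eqn:derivatives},
\[
e\le12h\sqrt{g(p_a(t))}+12h^2
\le12h\sqrt{e/\theta}+12h^2
\le\frac e2+\frac{72h^2}{\theta}+12h^2.
\]
Hence $e\le168h^2/\theta$, and Lemma~\ref{lem:squares} concludes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:shares}}\label{sec:proof-shares}

We first show that the uncertainty of a node is also a martingale up to a small drift. With the notation of Section~\ref{sec:proof-level} for a node $c$, we have $G_c(t)=\sum_ag(p_a(t))$. By Taylor's theorem at $p_a(t-1)$,
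\[
\bigl|\E[\Delta G_c(t)\mid\calF_{t-1}]\bigr|
\le\sum_a\Bigl(2\eta_a(t)+8\,\E[(\Delta p_a(t))^2\mid\calF_{t-1}]\Bigr).
\]
Applying~\eqref{eqn:drift}, and Lemma~\ref{lem:squares} with $\hat p_a=p_a$, we get
\begin{equation}\label{eqn:G-drift}
\E\Bigl[\sum_t\bigl|\E[\Delta G_c(t)\mid\calF_{t-1}]\bigr|\Bigr]\le10D_c.
\end{equation}

Now fix an internal node $v$, and write $\Gamma$, $d$, and $\pi$ for $\Gamma_v$, $d_v$, and $\pi^v$. All vectors below are indexed by $\ch(v)$. The tracker maintains a vector $z$ whose entries are nonnegative multiples of $\theta$. Initially, $z=0$ and $\pi$ is an arbitrary probability vector. If $\Gamma(t)=0$, then $z$ and $\pi$ do not change at time $t$. Otherwise, let $\rho_c:=G_c(t)/\Gamma(t)$. As long as some coordinate has $|z_c-\rho_c|\ge\theta$, move $z_c$ by $\theta$ toward $\rho_c$. Finally, set
\[
y_c:=(z_c-\theta)^+,\qquad\pi:=y/\norm{y}_1.
\]

After such an update, $|z_c-\rho_c|<\theta$ for all $c$. In particular, $z_c=0$ whenever $\rho_c=0$, so $z$ has at most $d\le2k$ nonzero entries. It follows that
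\[
\norm{z}_1\le1+\theta d\le2,\qquad y_c\le\rho_c,\qquad\norm{y}_1\ge1-2\theta d\ge\frac12.
\]
Thus $\pi$ is well defined and satisfies the first claim of the lemma. The identity $y=\norm{y}_1\pi$ holds at all times, including initially. So whenever $\Gamma(t)>0$,
\begin{equation}\label{eqn:normalize}
\norm{\Delta\pi(t)}_1\le\frac{2\norm{\Delta y(t)}_1}{\norm{y(t)}_1}\le4\norm{\Delta z(t)}_1.
\end{equation}

To bound the movement of $z$, let $\mathbf e_c$ be the $c$-th unit vector, and consider the potential
\[
\Psi(z,G):=\sum_{c\in\ch(v)}G_c\norm{z-\mathbf e_c}_2^2.
\]
It is nonnegative and starts at zero. For fixed $z$, it is linear in $G$, with coefficients at most $(\norm{z}_1+1)^2\le9$. By~\eqref{eqn:G-drift}, replacing $G(t-1)$ with $G(t)$ while holding $z(t-1)$ fixed increases $\Psi$ by at most $90\sum_{c}D_c$ in expectation, summed over all $t$.

On the other hand, when $\Gamma>0$ we can write
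\[
\Psi(z,G)=\Gamma\cdot\bigl(\norm{z-\rho}_2^2+1-\norm{\rho}_2^2\bigr).
\]
Each move of a coordinate of $z$ decreases $\norm{z-\rho}_2^2$ by at least $\theta^2$. Hence the update at time $t$ decreases $\Psi$ by at least $\theta\,\Gamma(t)\norm{\Delta z(t)}_1$. Therefore
\[
\E\Bigl[\sum_t\Gamma(t)\norm{\Delta z(t)}_1\Bigr]\le\frac{90}{\theta}\sum_{c\in\ch(v)}D_c,
\]
and the second claim follows from~\eqref{eqn:normalize}. \qed

\section{Online Rounding}\label{sec:rounding}

In this section, we round fractional flows online at the loss of a constant factor. The rounding of~\cite{BBMN15} is stated for a fixed number of servers, all located at leaves. We therefore include a proof, which works one node at a time as in~\cite{Ope26}.

\begin{theorem}\label{thm:rounding}
Let $q(0)=0,q(1),q(2),\ldots$ be feasible flows on a $16$-HST, revealed online. There is a randomized online procedure that maintains integral feasible flows $Q(t)$, with $Q(0)=0$, such that
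\[
\E\Bigl[\sum_t\sum_vw_v|\Delta Q_v(t)|\Bigr]\le24\sum_t\sum_vw_v|\Delta q_v(t)|.
\]
\end{theorem}

We say that an integer-valued random variable $Z$ \emph{rounds} $y\in\R$ if $\E[Z]=y$ and $Z\in\{\lfloor y\rfloor,\lceil y\rceil\}$. For vectors, we apply this definition to each coordinate.

\begin{lemma}\label{lem:star}
Let $y,y'\in\R^j$. On a finite probability space, let $Z$ round $y$ and let $W$ round $\sum_iy'_i$. Using additional randomness, we can generate a vector $Z'$ that rounds $y'$ and satisfies $\sum_iZ'_i=W$ and
\[
\E\norm{Z'-Z}_1\le7\norm{y'-y}_1+6\,\E\Bigl|W-\sum_iZ_i\Bigr|.
\]
\end{lemma}

We defer the proof of Lemma~\ref{lem:star} to Section~\ref{sec:proof-star}.

\begin{proof}[Proof of Theorem~\ref{thm:rounding}]
For an internal node $v$, let $y^v(t)$ be the vector consisting of the values $q_c(t)$ for $c\in\ch(v)$ and the parked amount $q_v(t)-\sum_{c\in\ch(v)}q_c(t)$. Define $Z^v(t)$ from $Q(t)$ in the same way. We maintain that $Z^v(t)$ rounds $y^v(t)$ for every internal $v$, and that $Q_\rt(t)=0$. Rounding preserves integer lower bounds, so $Q(t)$ is then feasible.

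At time $t$, we process the internal nodes from the root downward. At $v$, we apply Lemma~\ref{lem:star} with
\[
y=y^v(t-1),\qquad y'=y^v(t),\qquad Z=Z^v(t-1),\qquad W=Q_v(t),
\]
and we read off $Q_c(t)$ for $c\in\ch(v)$ from $Z'$. The underlying probability space consists of $Q(t-1)$ and the entries of $Q(t)$ generated so far. Its law is determined by $q(0),\ldots,q(t)$, so this step can be carried out online.

Let $M_v:=\sum_t|\Delta q_v(t)|$ and $K_v:=\E[\sum_t|\Delta Q_v(t)|]$. Since $\norm{\Delta y^v(t)}_1\le|\Delta q_v(t)|+2\sum_{c\in\ch(v)}|\Delta q_c(t)|$, Lemma~\ref{lem:star} gives
\[
\sum_{c\in\ch(v)}K_c\le14\sum_{c\in\ch(v)}M_c+7M_v+6K_v.
\]
Multiply this by the length of the edges below $v$, and sum over all internal $v$. Since $M_\rt=K_\rt=0$, we get
\[
\Bigl(1-\frac6{16}\Bigr)\sum_vw_vK_v\le\Bigl(14+\frac7{16}\Bigr)\sum_vw_vM_v,
\]
which implies the theorem.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:star}}\label{sec:proof-star}

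Let $J_i:=[\lfloor y'_i\rfloor,\lceil y'_i\rceil]$. Call a random integer vector $Z'$ \emph{admissible} if $\E[Z']=y'$ and $\sum_iZ'_i=W$, and let
\[
F(Z'):=\E\norm{Z'-Z}_1+5\,\E\Bigl[\sum_i\dist(Z'_i,J_i)\Bigr].
\]

We first construct an admissible vector with small $F$. Since $Z_i$ has the law of $\lfloor y_i+U_i\rfloor$ for a uniform $U_i\in[0,1)$, we can sample such a $U_i$ with $Z_i=\lfloor y_i+U_i\rfloor$. Then $Z^0_i:=\lfloor y'_i+U_i\rfloor$ rounds $y'_i$, and $\E|Z^0_i-Z_i|=|y'_i-y_i|$. The discrepancy $\xi:=W-\sum_iZ^0_i$ has mean zero and satisfies
\[
\E|\xi|\le\norm{y'-y}_1+\E\Bigl|W-\sum_iZ_i\Bigr|.
\]
Let $Z^1$ be obtained by adding $\xi$ to the first coordinate of $Z^0$. Then $Z^1$ is admissible, and
\[
F(Z^1)\le\norm{y'-y}_1+6\,\E|\xi|\le7\norm{y'-y}_1+6\,\E\Bigl|W-\sum_iZ_i\Bigr|.
\]

Fix a bounded box that contains all values of $Z^1$. Among the admissible vectors with values in this box, let $Z'$ minimize $F$. A minimizer exists because the possible joint laws form a compact polytope. It remains to show that $Z'_i\in J_i$ almost surely for every $i$.

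Suppose that $Z'_i>\lceil y'_i\rceil$ in some outcome $\omega$ of positive probability. The case $Z'_i<\lfloor y'_i\rfloor$ is symmetric. Since $\E[Z'_i]=y'_i$, there is an outcome $\omega'$ of positive probability with
\[
Z'_i(\omega')\le\lceil y'_i\rceil-1\le Z'_i(\omega)-2.
\]
The values of $W$ in the two outcomes differ by at most one. So some other coordinate $h$ has $Z'_h(\omega')\ge Z'_h(\omega)+1$.

For a small $\varepsilon>0$, move one unit from coordinate $i$ to coordinate $h$ on a part of $\omega$ of probability $\varepsilon$. Do the reverse on a part of $\omega'$ of the same probability. The result is admissible and stays in the box. The first term of $F$ increases by at most $4\varepsilon$. In the second term, the contribution of coordinate $i$ decreases by at least $5\varepsilon$. The contribution of coordinate $h$ does not increase, because $\dist(\cdot,J_h)$ is convex. This contradicts the minimality of $F(Z')$. \qed

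\section{Competitive Ratios}\label{sec:ratios}

We are now ready to state our main theorem and its counterpart for general metrics.

\begin{theorem}[Main Theorem]\label{thm:main}
On every ultrametric, there is an $O(k)$-competitive randomized algorithm for online metric matching with $k$-bounded instances, and in particular for $k$-taxi. Conversely, for every $k$ there is a finite ultrametric on which every randomized $k$-taxi algorithm has competitive ratio $\Omega(k)$.
\end{theorem}

\begin{theorem}\label{thm:general}
On every $n$-point metric, there is an $O(k\log n)$-competitive randomized algorithm for online metric matching with $k$-bounded instances, and in particular for $k$-taxi. For every $k$, there is a metric space on which every randomized $k$-taxi algorithm has competitive ratio $\Omega(k^2)$.
\end{theorem}

The lower bounds go through the problem of \emph{chasing sets of size $b$}. In this problem, a chaser starts at a given point and is shown nonempty sets $S_1,S_2,\ldots$ of at most $b$ points each. After seeing $S_t$, it must move to a point of $S_t$, and it pays the distance traveled.

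\begin{lemma}\label{lem:reduction}
If there is an $\alpha$-competitive randomized $k$-taxi algorithm on $\calX$, then there is an $\alpha$-competitive randomized algorithm for chasing sets of size $\lfloor(k+1)/2\rfloor$ on $\calX$. Additive constants may be allowed on both sides.
\end{lemma}

\begin{lemma}\label{lem:chasing}
For every $b\ge1$, there is a finite ultrametric on which every randomized algorithm for chasing sets of size $b$ has competitive ratio at least $b/54$, even if an additive constant is allowed.
\end{lemma}

We defer the proofs of these lemmas to Sections~\ref{sec:proof-reduction} and~\ref{sec:proof-chasing}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:minimax}, it suffices to prove the upper bound for a known, finitely supported distribution $\D$. Its instances involve finitely many points, so we may replace the ultrametric by a $16$-HST at the loss of a constant factor. Theorems~\ref{thm:fractional} and~\ref{thm:rounding} give integral feasible flows whose expected total movement is $O(k)\cdot\E[\opt(I)]$. Lemma~\ref{lem:lazy} converts them into an online matching algorithm of no greater cost.

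The lower bound follows from Lemmas~\ref{lem:reduction} and~\ref{lem:chasing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By~\cite{FRT04}, every $n$-point metric $\delta$ admits a random ultrametric $\delta'$ such that $\delta'\ge\delta$ always holds and $\E[\delta'(x,y)]\le O(\log n)\cdot\delta(x,y)$ for all $x,y$. We sample $\delta'$ and run the algorithm of Theorem~\ref{thm:main} on it. The cost under $\delta$ is at most the cost under $\delta'$, and the expected optimum under $\delta'$ is $O(\log n)\cdot\opt(I)$. This proves the upper bound.

By~\cite{BCR23}, for every $b$ there is a metric space on which the randomized competitive ratio of chasing sets of size $b$ is $\Omega(b^2)$. The lower bound then follows from Lemma~\ref{lem:reduction}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduction}}\label{sec:proof-reduction}

We keep $k+1$ \emph{slots}, each located at a point, and divide them into two banks of at least $\lfloor(k+1)/2\rfloor$ slots each. Initially, all slots and all $k$ taxis are at the starting point of the chaser. To \emph{relocate} a slot from $u$ to $v$, we issue the trip $(u,v)$ and move the slot to $v$.

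When a set $S_t$ arrives, we relocate the slots of the first bank one at a time, so that their set of locations becomes exactly $S_t$. We then do the same with the second bank. The resulting trips depend only on the sequence of sets.

By Lemma~\ref{lem:lazy}, we may assume that the taxi algorithm uses a taxi at the pickup point whenever it has one. We claim that its multiset of taxis always equals the multiset of slots with one point removed, which we call the \emph{hole}. Consider a trip $(u,v)$. If there is a taxi at $u$, the algorithm pays nothing and the hole stays in place. Otherwise, the hole is at $u$. The algorithm then fetches a taxi from some point $x$ and pays $\delta(u,x)$, and the hole moves to $x$. So the claim holds, and the cost of the algorithm equals the distance traveled by the hole. After both banks have been relocated, the hole lies in $S_t$. Our chaser moves to this point, and by the triangle inequality it pays no more than the taxi algorithm.

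It remains to compare the two optima. Let $x_0,x_1,x_2,\ldots$ be an optimal path of the chaser. We let the taxis occupy all slots but one, and we can move the vacancy to another slot by paying the distance between the two. Before round $t$, we put the vacancy in a slot of the second bank at $x_{t-1}$, which is free of charge. After the first bank has been relocated, we move the vacancy to a slot of the first bank at $x_t$, at cost $\delta(x_{t-1},x_t)$. A vacant slot is never relocated, so every trip is served at no further cost. By Lemma~\ref{lem:lazy}, the optimum of the taxi instance is at most that of the chasing instance. \qed

\subsection{Proof of Lemma~\ref{lem:chasing}}\label{sec:proof-chasing}

We construct, by induction on $b$, a finite ultrametric $U_b$ and numbers $A_b,B_b>0$ such that $U_b$ has diameter at most $A_b$ and $A_b/B_b\ge\max\{1,b/54\}$. For every $x\in U_b$, we also construct a finitely supported random sequence $\Sigma_b(x)$ of sets of size at most $b$. It ends with a singleton and has the following properties.
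\begin{enumerate}
\item[(a)] The expected optimal cost of chasing $\Sigma_b(x)$ from $x$ is at most $B_b$.
\item[(b)] Every deterministic online chaser that starts at $x$ pays at least $A_b$ in expectation on $\Sigma_b(x)$, even if it may quit at any time for the price $2A_b$.
\end{enumerate}
This implies the lemma. Indeed, concatenate $N$ such sequences, each drawn independently from the point where the previous one ends. The expected optimum is at most $NB_b$, while every online algorithm pays at least $NA_b$ in expectation. Letting $N\to\infty$ removes any additive constant.

For $b=1$, let $U_1$ consist of two points at distance $1$. The sequence $\Sigma_1(x)$ is the single set containing the other point, and $A_1=B_1=1$.

For the inductive step, define
\[
\alpha:=A_b/B_b,\qquad s:=\lceil8\alpha\rceil\le9\alpha,\qquad L:=3s^2.
\]
Let $U_{b+1}$ consist of two copies of $U_b$, called \emph{sides}, with distance $2A_b$ between any two points on different sides. This is an ultrametric.

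To generate $\Sigma_{b+1}(x)$, we keep one \emph{current point} on each side. Initially, it is $x$ on the side of $x$ and an arbitrary point on the other side. We play $L$ rounds. In each round, we choose a side uniformly at random and draw a fresh copy of $\Sigma_b(y)$ on that side, where $y$ is its current point. We present these sets, each enlarged by the current point of the other side. The final singleton of $\Sigma_b(y)$ then becomes the current point of the chosen side. After the last round, we present the singleton containing the current point of the side that was chosen less often, breaking ties arbitrarily. All sets have size at most $b+1$. We define
\[
A_{b+1}:=\frac L2A_b,\qquad B_{b+1}:=\Bigl(\frac L2-\frac s4\Bigr)B_b.
\]
The diameter of $U_{b+1}$ is $2A_b\le A_{b+1}$, and
\[
\frac{A_{b+1}}{B_{b+1}}\ge\alpha\Bigl(1+\frac{s}{2L}\Bigr)=\alpha+\frac{\alpha}{6s}\ge\alpha+\frac1{54}.
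\]

To prove (a), let $H$ be the difference between the numbers of rounds played on the two sides. It is a sum of $L$ independent signs, so $\E[H^2]=L$ and $\E[H^4]\le3L^2$. By H\"older's inequality,
\[
\E|H|\ge\frac{\E[H^2]^{3/2}}{\E[H^4]^{1/2}}\ge\sqrt{L/3}=s.
\]
An offline chaser first moves to the current point of the side that will be chosen less often. It follows an optimal path in the rounds played on that side, and it stays in place in the other rounds. Since $2A_b\le sB_b/4$, its expected cost is at most
\[
2A_b+\frac{L-s}{2}B_b\le B_{b+1}.
\]

To prove (b), note that the price of quitting is $2A_{b+1}=LA_b\ge2A_b+L\cdot A_b/2$. If the chaser quits, we may therefore charge $2A_b$ of this price to the current round and $A_b/2$ to each later round. We also charge each round for the movement during it.

We claim that, conditioned on the past, the expected charge of each round is at least $A_b/2$. This is clear if the chaser has already quit. Otherwise, it begins the round at one of the two current points, and with probability $1/2$ the round is played on its side. In that case, it acts as a chaser for $\Sigma_b$ until it either changes sides or quits, and each of these actions is charged $2A_b$. By the inductive hypothesis, the expected charge in this case is at least $A_b$, which proves the claim. Summing over the $L$ rounds gives (b). \qed

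\section{Discussion and Future Directions}

In this paper, we show that the randomized competitive ratio of $k$-taxi on ultrametrics is $\Theta(k)$, and that the same upper bound holds for online metric matching with arbitrary server arrivals. For $n$-point metrics, the loss due to the tree algorithm thus drops from exponential to linear in $k$.

The main remaining question is whether a ratio polynomial in $k$ is achievable on every metric space. By Theorem~\ref{thm:general}, one cannot hope for better than $O(k^2)$. For $k$-server, the distortion of a static embedding was removed in~\cite{Ope26} through partitions that adapt to the posterior of the optimal solution. In our setting, such partitions would have to be stable under the arrival of servers, which changes the posterior at no cost to the optimum. We do not know how to achieve this. It would also be interesting to find an explicit and efficient algorithm with the guarantee of Theorem~\ref{thm:main}.

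\appendix

\section{Proof of Lemma~\ref{lem:minimax}}\label{app:minimax}

We follow the minimax and compactness argument of~\cite{Ope26}. First, fix a finite set $\mathcal I$ of $k$-bounded instances. Up to their behavior on prefixes of these instances, there are finitely many deterministic online algorithms. Consider the finite zero-sum game in which one player chooses such an algorithm $\calA$, the other chooses $I\in\mathcal I$, and the first pays the second $\cost(\calA;I)-\alpha\cdot\opt(I)$. By assumption, every mixed strategy of the second player has a response with nonpositive expected payment. By the minimax theorem, a single randomized algorithm satisfies $\cost(\calA;I)\le\alpha\cdot\opt(I)$ for all $I\in\mathcal I$.

Next, a randomized online algorithm is described by the probabilities $x(I,\mu)\in[0,1]$ that it produces the matching $\mu$ on the instance $I$. Conversely, such numbers describe an $\alpha$-competitive online algorithm if the following conditions hold for every $k$-bounded $I$.
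\begin{enumerate}
\item The numbers $x(I,\mu)$ sum to one over the feasible matchings $\mu$ of $I$.
\item If $I'$ is a $k$-bounded extension of $I$ by one event, then each $x(I,\mu)$ equals the sum of $x(I',\mu')$ over the matchings $\mu'$ that extend $\mu$.
\item The expected cost of a matching drawn from $x(I,\cdot)$ is at most $\alpha\cdot\opt(I)$.
\end{enumerate}
Indeed, the algorithm extends its current matching $\mu$ to $\mu'$ with probability $x(I',\mu')/x(I,\mu)$.

Each condition is closed and involves finitely many coordinates. By the first paragraph, any finitely many of them can be satisfied simultaneously. The product of the intervals $[0,1]$ is compact by Tychonoff's theorem, so all of them can be satisfied simultaneously. \qed

\end{document}
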